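\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bg}{\mathbf g}
\newcommand{\sM}{\mathsf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\off}{\operatorname{off}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}

\title{Split Jacobians in Every Characteristic and in Complementary Dimension}
\author{Claude}
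\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that curves whose Jacobians split, up to prime-to-$p$ isogeny, into factors of prescribed dimensions are Zariski dense in $\sM_{g,\overline\F_p}$ whenever their locus has non-negative expected dimension. This holds for every prime $p$. Urbanik and Yang proved it when the expected dimension is positive and $p$ is sufficiently large. Our proof uses Mumford curves and the growth of the Witt coordinates of crystalline projectors.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Results}

The Jacobian of the generic curve of genus $g$ is simple, and a dimension count in $\sA_g$ suggests which decompositions should nevertheless occur on a dense subset of $\sM_g$. We show that in positive characteristic all of them do. Fix distinct primes $p$ and $\ell$, and put $k=\overline\F_p$.

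\begin{definition}
Let $\bg=(g_1\le\dots\le g_r)$ be a partition of $g$. The codimension of the image of $\prod\sA_{g_\alpha}$ in $\sA_g$ is
\[\delta=\delta(\bg)=\sum_{\alpha<\beta}g_\alpha g_\beta .\]
A principally polarized abelian variety $(A,\lambda)$ is \textbf{$\bg$-split} if, over an algebraic closure, there are principally polarized $(A_\alpha,\lambda_\alpha)$ of dimension $g_\alpha$ and an isogeny $\psi:\prod A_\alpha\to A$ with $\psi^*\lambda=\ell^n\prod\lambda_\alpha$ for some $n$.
\end{definition}

\begin{theorem}\label{main}
Let $g\ge2$ and $\delta(\bg)\le 3g-3$. For all primes $p\ne\ell$, the curves with $\bg$-split Jacobian are Zariski dense in $\sM_{g,k}$.
\end{theorem}

The main theorem of Urbanik and Yang \cite[Thm.~1.2]{UY} gives density, for prime-to-$p$ isogenies, when $\delta<3g-3$ and $p$ exceeds a constant depending on $\bg$. For $\bg=(1,g-1)$ they allow every $p$. Theorem~\ref{main} removes the restriction on $p$, uses a single auxiliary prime, and includes the case $\delta=3g-3$, where the expected dimension is zero. Equality holds for ten partitions, of genus between $6$ and $13$; they are listed in \S\ref{boundary}. One of them gives the case $g=6$ of the following.

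\begin{corollary}
For $2\le g\le6$ and every $p$, the curves whose Jacobian is $\ell$-power isogenous to a product of elliptic curves are Zariski dense in $\sM_{g,k}$.
\end{corollary}

The AIM conjecture, as stated in \cite[Conj.~1.3]{UY}, concerns generically ordinary subvarieties $X,Y$ of a mod $p$ Shimura variety whose dimensions add up to at least that of the ambient space. It predicts that the pairs related by a prime-to-$p$ Hecke correspondence are dense in $X\times Y$.

\begin{corollary}
The AIM conjecture holds, for every $p$ and in its whole range of dimensions, when $X$ is the Torelli locus and $Y$ is the image of $\prod\sA_{g_\alpha}$.
\end{corollary}

Indeed, as observed in \cite{UY}, the points of $Y$ related to a given ordinary split point are dense, by Chai's theorem on Hecke orbits \cite{Ch}. We make no claim when $\delta>3g-3$.

\subsection{Likely and Just-Likely Intersections}

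Over $\C$, density results for non-simple Jacobians go back to Colombo and Pirola \cite{CP}, and the whole range $\delta\le3g-3$ follows from \cite{KU}. These arguments move a special subvariety by real group elements, which has no direct analogue over $k$.

In \cite{UY}, split loci are deformed out of the boundary of $\sM_g$. This produces positive-dimensional families, so it needs $\delta<3g-3$. Excess intersections are controlled by spreading out a complex Ax--Schanuel theorem, which excludes finitely many primes.

Intersections of expected dimension zero in characteristic $p$ have been treated for curves against modular correspondences \cite{CO}, for curves against special divisors \cite{MST,Ta,JSY}, and for pairs of curves on Hilbert modular surfaces \cite{AHS}. These works compare local and global intersection numbers. In \cite{UY} they are applied to split an abelian surface factor in a family. A partition such as $(5,6)$ has codimension $30$ and no intermediate splitting type, so it requires another method.

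\subsection{Proof Strategy}

For $\delta<3g-3$ we work near a totally degenerate curve whose tropical period matrices span the space of pentadiagonal symmetric matrices. We find a transverse real splitting of a tropical Jacobian, approximate it by a rational one, and lift it to a Mumford curve. This is a tropical form of the argument of \cite{CP}; the lifting step is in the spirit of \cite{OP}.

For $\delta=3g-3$ we realize the Torelli locus $V$ as a divisor in a variety $V'$ in which curves of split points are dense. If the theorem failed, these curves would miss $V$ on a suitable blow-up. On the $n$-th Igusa cover we construct a $\delta$-tuple $u_n$ of functions from the $n$-th Witt coordinates of crystalline projectors. Their poles have order $O(p^n)$ in general and only $O(n)$ along split curves. A computation at a superspecial point shows that $u_n$ has normalized degree at least a constant times $p^{n\delta}$ on $V$. Siu's bigness criterion then gives a contradiction.

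The contrast between $p^n$ and $n$ reflects the logarithmic decay of unit-root crystals \cite{DS,KM}; in genus one it is the failure of $E_2$ to overconverge \cite{CGJ}. Our use of Siu's criterion resembles the height inequality of \cite{DGH}.

\subsection{Notations and conventions}

We assume $r\ge2$ and write ``split'' for ``$\bg$-split''. Divide $\{1,\dots,g\}$ into consecutive blocks $I_\alpha$ of size $g_\alpha$. For a symmetric matrix $B$, let $\off(B)$ be the $\delta$-tuple of its entries in the blocks $I_\alpha\times I_\beta$, $\alpha<\beta$. Put $\off_\gamma(B)=\off(\gamma^TB\gamma)$. The entrywise $p$-th power of a matrix $w$ is $w^{(p)}$. The valuation of a matrix or tuple is the minimum over its entries.

Let $\sS$ be the connected Siegel variety of genus $g$ and full level $\ell^2$ over $k$, with Hodge bundle $\mathbb E$. Let $V\subset\sS$ be the closure of the Jacobian locus. We use \cite{FC} for degenerations and compactifications.

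Every split point lies in the image of a finite morphism $\xi:Y\to\sS$, where $Y$ is a product of Siegel varieties of genera $g_\alpha$ and $\ell$-power level, and $\xi$ divides by a constant subgroup. These morphisms lift to $W(k)$. In particular the split locus is a countable union of closed $k$-subvarieties, so it suffices to find split points over extensions of $k$.

\section{Band Matrices}

Let $\Lambda$ be the lattice of symmetric integer $g\times g$ matrices with $B_{ij}=0$ for $|i-j|>2$. It has rank $3g-3$.

\subsection{Positive expected dimension}

\begin{definition}
A space of complex symmetric matrices is \textbf{transverse} if, for some $\gamma\in\GL_g(\C)$, the restriction of $\off_\gamma$ to it is surjective and has an invertible matrix in its kernel.
\end{definition}

\begin{lemma}\label{rank}
The matrices of rank $n$ in $\Lambda_\C$ form a set of dimension at most $3n$.
\end{lemma}
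\begin{proof}
We induct on $g$. A zero first row can be deleted. If $B_{11}\ne0$, take the Schur complement of $B_{11}$; this lowers the rank by one and forgets at most three entries. If $B_{11}=0\ne B_{12}$, take the Schur complement of the first $2\times2$ block. If $B_{11}=B_{12}=0\ne B_{13}$, delete rows and columns $1$ and $3$. The last two operations lower the rank by two and forget at most five entries. In all cases the smaller matrix is again pentadiagonal.
\end{proof}

If $m=g-g_r\le3$ and $g\ge2$, then
\begin{equation}\label{small}
\delta(\bg)\le m(g-m)+\tbinom m2<3g-3 .
\end{equation}

\begin{proposition}\label{strict}
If $\delta<3g-3$, then $\Lambda_\C$ is transverse.
\end{proposition}
\begin{proof}
Let $\mathbf c=(c_\alpha)$ with $0\le c_\alpha\le g_\alpha$, and put $c=\sum c_\alpha$. If $c\ge2$, then $\delta(\mathbf c)<3c-3$. Otherwise \eqref{small} gives $c-c_\alpha\ge4$ for all $\alpha$, so raising any $c_\alpha$ by one raises $\delta(\mathbf c)$ by at least $4$. The inequality $\delta(\mathbf c)\ge3c-3$ would then persist up to $\bg$.

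The symmetric matrices of corank $c$ form one $\GL_g(\C)$-orbit. In it, the block diagonal matrices with coranks $\mathbf c$ have codimension
\[\delta+\textstyle\sum\binom{c_\alpha+1}2-\binom{c+1}2=\delta-\delta(\mathbf c).\]
By Kleiman's theorem \cite{Kl}, a general translate of this locus meets $\Lambda_\C$ properly inside the orbit. So for general $\gamma$, the corresponding stratum of $\ker(\off_\gamma|_{\Lambda_\C})$ has dimension at most
\[3g-3-\delta\quad(c=0),\qquad 3g-4-\delta\quad(c=1),\qquad 3(g-c)-\delta+\delta(\mathbf c)\quad(c\ge2),\]
the last by Lemma~\ref{rank}. The last two bounds are less than $3g-3-\delta$, while the kernel has at least that dimension. Hence it has exactly that dimension, and its general element is invertible.
\end{proof}

\subsection{Expected dimension zero}\label{boundary}

Put $m=g-g_r$ and $\delta'=\delta(g_1,\dots,g_{r-1})$. The equation $\delta=3g-3$ reads $(m-3)g_r+\delta'=3m-3$. By \eqref{small} it forces $m\ge4$. For $m\ge6$, the bound $\delta'\ge m(m-g_r)/2$ makes the left side at least $m^2/2$, which is too large. The solutions with $m=4,5$ are the ten partitions in Table~\ref{tab}.

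\begin{proposition}\label{integral}
If $\delta=3g-3$, there is $\gamma\in\GL_g(\Z)$ such that $\off_\gamma:\Lambda\otimes\F_p\to\F_p^\delta$ is bijective for every $p$.
\end{proposition}
\begin{proof}
Identify $\Z^m$ with the linear forms in the first $m$ of the variables $x,y,z,w,u$, grouped in order into blocks of sizes $g_1,\dots,g_{r-1}$. Declare the product of variables from different blocks to be zero. Table~\ref{tab} gives a basis $b_1,\dots,b_m$ of $\Z^m$ and forms $c_1,\dots,c_{g-m}$. Extend $b_i$ to $i\in\Z$ with period $m$. Put $c_i=0$ for $i\le0$ and $c_i=b_i$ for $i>g-m$. The last column lists, up to sign and in lexicographic order, the nonzero forms
\[R_{ij}=c_jb_i-c_ib_j\qquad(1\le j-i\le m-3).\]
In each row, successive elimination of monomials shows that they span over $\Z$ all quadratic monomials within blocks.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
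\begin{tabular}{l|p{3.2cm}|p{3.1cm}|p{6cm}}
$\bg$&$b_1,\dots,b_m$&$c_1,\dots,c_{g-m}$&$\pm R_{ij}$\\\hline
$(1,1,1,1,3)$&$y$, $y+z$, $w$, $x+w$&$x+y,0,z$&$x^2$, $y^2$, $z^2$, $w^2$\\
$(1,1,2,4)$&$z$, $y+w$, $w$, $x+z$&$x+y,0,w,0$&$x^2$, $y^2$, $w^2$, $zw$, $z^2$\\
$(2,2,5)$&$y$, $y+w$, $z$, $x+z$&$x,0,w,0,z$&$x^2$, $xy$, $w^2$, $zw$, $z^2$, $y^2-zw$\\
$(1,3,6)$&$y$, $z$, $w$, $x+y$&$w,0,z,0,x,y+w$&$yw$, $zw$, $z^2$, $yz$, $x^2$, $y^2+yw$, $zw-yw-w^2$\\
$(4,9)$&$x,y,z,w$&$w,0,y,y,z,z,x,x,0$&$w^2$, $yw$, $y^2$, $yz-yw$, $zw-xy$, $xz-yz$, $xy-z^2$, $xz-xw$, $x^2$, $xy$\\\hline
$(1,1,1,1,1,1)$&$x+y-w-u$, $z+w$, $u$, $x+z$, $y+z$&$x+y$&$x^2$, $y^2$, $z^2$, $w^2$, $u^2$\\
$(1,2,2,2)$&$x+y+u$, $x+z$, $u$, $y+w$, $z$&$y$, $x+z-w$&$y^2$, $yz$, $z^2$, $x^2-wu$, $u^2$, $wu$, $w^2$\\
$(2,3,3)$&$w+u$, $y+z+u$, $w$, $x+z$, $y+w$&$x$, $y+u$, $w-u$&$x^2$, $xy$, $y^2+wu$, $wu+u^2-xy$, $w^2-u^2$, $zw-zu-u^2$, $z^2$, $zu$, $wu$\\
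$(1,4,4)$&$x,y,z$, $x+w$, $w+u$&$y,u,0,z$&$yw$, $yw+yu$, $wu+u^2$, $y^2$, $yz$, $zu$, $yz-wu$, $z^2$, $zw+zu$, $w^2+wu-zw-zu$, $x^2$\\
$(5,6)$&$x,y,z,w,u$&$y,u,0,z,x+y,w$&$yw$, $yu$, $u^2$, $xu-y^2$, $yz$, $zu$, $yz-wu$, $z^2$, $xz+yz$, $xw+yw-zu$, $w^2-xz$, $wu-x^2-xy$, $yu-xy-y^2$, $xy-yw$, $xz-zw$
\end{tabular}
\caption{The partitions with $\delta=3g-3$.}\label{tab}
\end{table}

Let $\mathbf 1_i\in\Z^g$ be the sum of the standard basis vectors with index $\equiv i\pmod m$, and let $\mathbf 1_{\le i}$ be the part of this sum with index at most $i$. The vectors $\mathbf 1_{\le1},\dots,\mathbf 1_{\le g}$ form a basis. Define $\iota:\Z^m\to\Z^g$ by $b_i\mapsto\mathbf 1_i$, and $\pi:\Z^g\to\Z^m$ by $\mathbf 1_{\le i}\mapsto c_i$. Then $\pi\iota=1$. Take as columns of $\gamma$ the images of the variables under $\iota$, followed by a basis of $\ker\pi$.

Suppose $B\in\Lambda\otimes\F_p$ and $\off_\gamma(B)=0$. Then the form $B'=\iota^*B$ is block diagonal, and $B(v,\iota b)=B'(\pi v,b)$. For $1\le j-i\le m-3$ the band condition gives
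\[B'(c_i,b_j)=B(\mathbf 1_{\le i},\mathbf 1_j)=B(\mathbf 1_{\le i},\mathbf 1_{\le j})=B(\mathbf 1_i,\mathbf 1_{\le j})=B'(c_j,b_i).\]
So $B'$ kills every $R_{ij}$, and $B'=0$. Thus $B\mathbf 1_i=0$ for all $i$. The first nonzero row of $B$ would be supported in three consecutive columns, which are distinct modulo $m$. Hence $B=0$.
\end{proof}

\section{Density Near a Cusp}

\begin{setup}\label{cusp}
Let $\mathcal B=k[[s_1,\dots,s_d]]$. Consider a principally polarized abelian scheme over $\mathcal B[1/s_1\cdots s_d]$ which extends to a semi-abelian scheme whose closed fibre is a torus. By \cite[Ch.~II--III]{FC} it has a symmetric multiplicative period matrix
\[q_{ij}=(\text{unit of }\mathcal B)\cdot\prod_e s_e^{(Q_e)_{ij}},\]
and $Q_\lambda=\sum\lambda_eQ_e$ is positive definite for $\lambda\in\R^d_{>0}$. Under a local map $\mathcal B\to k[[s]]$ killing no $s_e$, the generic fibre is the analytic quotient $\mathbb G_m^g/q$.
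\end{setup}

\begin{proposition}\label{trop}
Suppose the span of the $Q_e$ is transverse. For every nonzero $f\in\mathcal B$ there is a local $k$-homomorphism $\mathcal B\to k[[s]]$, not killing $fs_1\cdots s_d$, whose generic fibre is split.
\end{proposition}
\begin{proof}
The weights $\lambda\in\R_{>0}^d$ for which $f$ has a unique monomial of lowest weight form a dense open cone $\Omega$.

Given $(\lambda,\gamma)$, orthogonalize the blocks of columns of $\gamma$ with respect to $Q_\lambda$ by Gram--Schmidt, obtaining $\gamma'$. This is a rational map over $\mathbb Q$. It is defined, with $\gamma'=\gamma$, when $\gamma^TQ_\lambda\gamma$ is invertible and block diagonal. By transversality, $\off_{\gamma'}$ is therefore surjective on the span of the $Q_e$ for $(\lambda,\gamma)$ in a nonempty Zariski open set. This set meets $\Omega\times\GL_g(\R)$. So there is $\gamma\in\GL_g(\R)$ such that
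\[\mu:\R^d\to\R^\delta,\qquad\lambda\mapsto\off_\gamma(Q_\lambda)\]
is surjective and its kernel meets $\Omega$. This property is open in $\gamma$ and unaffected by scaling columns. As $\mathrm{SL}_g(\Z[1/\ell])$ is dense in $\mathrm{SL}_g(\R)$, we may take $\gamma$ integral with determinant a power of $\ell$. Choose $\lambda\in\Omega\cap\Z^d\cap\ker\mu$.

Let $q'$ be the matrix of the pairing $q$ on the columns of $\gamma$. Its entries between different blocks have the form $a_j(s)s^{\mu_j}$, where $a_j\in\mathcal B^\times$ and $\mu_1,\dots,\mu_\delta$ are the linearly independent rows of $\mu$. Choose $c\in(k^\times)^d$ with $a_j(0)c^{\mu_j}=1$ for all $j$, and substitute $s_e=c_e\varpi^{\lambda_e}(1+y_e)$. The equations $a_js^{\mu_j}=1$ define a closed subscheme of $\Spec k[[\varpi,y]]$ of dimension at least $d+1-\delta$. Modulo $\varpi$ they become $(1+y)^{\mu_j}=1$, of dimension $d-\delta$. So the subscheme has a $k[[s]]$-point with $\varpi\ne0$. At this point $q'$ is block diagonal, and $f\ne0$ because $\lambda\in\Omega$.

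Thus $\mathbb G_m^g/q'$ is a product of principally polarized varieties of dimensions $g_\alpha$. If $\ell^n\Z^g\subset\gamma\Z^g$, multiplication by $\ell^n$ on characters and on periods defines an isogeny $\mathbb G_m^g/q'\to\mathbb G_m^g/q$. It pulls the polarization back to $\ell^{2n}$ times the product polarization.
\end{proof}

\begin{construction}\label{graph}
On the vertices $0,\dots,g$, join $0$ to every other vertex, and join $i,j\ge1$ when $|i-j|\in\{1,2\}$. This graph triangulates the sphere: it is a strip of triangles together with the cone over its boundary (a triangle if $g=2$). Its dual is a trivalent graph of genus $g$. In the homology basis given by the faces $1,\dots,g$, the edge dual to $ij$ defines the functional $x_i-x_j$, where $x_0=0$.

Take the stable curve with rational components and this dual graph. The Jacobian of its universal deformation is as in Setup~\ref{cusp}, with $d=3g-3$. By the Picard--Lefschetz formula, the $Q_e$ are the forms $(x_i-x_j)^2$. They are a $\Z$-basis of $\Lambda$.
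\end{construction}

\begin{proof}[Proof of Theorem~\ref{main} for $\delta<3g-3$]
A proper closed subset of $\sM_g$ pulls back into the zero set of a nonzero $f\in\mathcal B$ in Construction~\ref{graph}. Apply Propositions~\ref{strict} and~\ref{trop}.
\end{proof}

\section{Growth of Crystalline Projectors}

From now on $\delta=3g-3=\dim V$, so $g\ge6$. Fix a supersingular elliptic curve $E$ and a point $x_0\in V$ representing $E^g$.

\subsection{Construction of the functions $u_n$}

\begin{setup}
Choose an affine neighbourhood $\Spec R$ of $x_0$ in the Siegel scheme over $W(k)$, with \'etale coordinates $X_i$. We require $\mathcal H=H^1_{\rm dR}$ to have a symplectic basis whose last $g$ vectors span $\mathbb E$. At $x_0$, we take this basis to come from bases $(\eta,F\eta)$ of the factors $H^1_{\rm dR}(E)$.

Let $\phi$ be a Frobenius lift on the weak completion $R^\dagger$. The $F$-isocrystal of an abelian scheme is overconvergent \cite{Be,Et}. So Frobenius on $\mathcal H$ has matrix $G\diag(1,p)$, with
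\[G=\begin{pmatrix}G_1&G_2\\G_3&G_4\end{pmatrix}\in\mathrm{Sp}_{2g}(R^\dagger).\]
Let $t,t'$ be the reductions of $G_1,G_3$ modulo $p$. Then $t$ is the Hasse--Witt matrix, $t(x_0)=0$ and $t'(x_0)=1$.

Embed the minimal compactification of $\sS$ by sections $F_j$ of a power of $\det\mathbb E$. We require $U=\{F_0\ne0\}$ to meet $V$ and to lie in the ordinary locus of $\Spec R/p$. Every neighbourhood of the generic point of $V$ contains such a $U$. For a real-valued field $(K,v)$ over $k$ and $x\in U(K)$, put
\[h=h(x)=-\min_j v\big((F_j/F_0)(x)\big)\ge0 .\]
A regular function on $U$, or on a finite cover of $U$, has valuation at least $-Ch$. Throughout, $C$ denotes constants that may depend on these choices but not on $K$, $x$ or $n$.
\end{setup}

In the rest of this section $K$ is complete and algebraically closed. For $y=\sum p^i[y_i]\in W(K)$ put
\[\nu_n(y)=\max(0,-v(y_0),\dots,-v(y_n)),\qquad\nu_{-1}=0,\]
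and for matrices take the maximum over the entries. Then
\begin{gather*}
\nu_n(y+y')\le\max(\nu_n(y),\nu_n(y')),\qquad\nu_n(yy')\le\max_{i+j=n}(\nu_i(y)+\nu_j(y')),\\
\nu_n(\phi y)=p\nu_n(y),\qquad\nu_n(py)=\nu_{n-1}(y).
\end{gather*}
A point $x\in U(K)$ has a unique Frobenius-equivariant lift $\theta:R^\dagger\to W(K)$, and $\theta^*\mathcal H$ is the Dieudonn\'e module of $A_x$. The map $R^\dagger\to W(R/p)$ defined by $\phi$ lands in the overconvergent Witt vectors \cite[\S3]{DLZ}: the $i$-th Witt coordinate of the image of any element has degree $O((i+1)p^i)$ in generators of $R/p$. Omitting $\theta$ from the notation, we get
\begin{equation}\label{oc}
\nu_n(G^{\pm1}),\ \nu_n(G_1^{-1})\le C(n+1)h .
\end{equation}
For $G_1^{-1}$, use that $t^{-1}$ is regular on $U$ and expand a geometric series.

\begin{construction}
Let $U_n\to U$ be the finite \'etale cover parametrizing bases of $H^1_{\text{\'et}}(A,\Z/p^{n+1})$, and let $U_\infty=\varprojlim U_n$. At a point of $U_\infty(K)$, the Dieudonn\'e module is the sum of its slope $0$ part, which has a given Frobenius-fixed basis, and its slope $1$ part, which has the dual basis. Let $\varepsilon^\beta$ be the coordinate projector onto the vectors of both bases with index in $I_\beta$. It is self-adjoint and commutes with Frobenius. In the algebraic basis of $\mathcal H$, write
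\[\varepsilon=\varepsilon^\beta=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad c=\sum p^n[c_n],\]
and similarly for $a,b,d$.

Modulo $p$, the Frobenius-fixed basis consists of the columns of $\binom{w}{t'w^{(p)}}$, where $w=tw^{(p)}$. The invertible matrix $w$ is regular on $U_0$. Put $z_n=w^Tc_nw$. Define $u_n$ to be the $\delta$-tuple formed by the blocks $I_\alpha\times I_\beta$, $\alpha<\beta$, of the matrices $z_n$ attached to the $\varepsilon^\beta$. The slope decomposition exists over any perfect base, so $u_n$ is a tuple of regular functions on the perfection of $U_n$.
\end{construction}

Let $\Pi$ be the diagonal projector for $I_\beta$. We have $b_0=0$, $a_0w=w\Pi$ and $d_0=a_0^T$. Applying $\varepsilon$ to the fixed basis gives
\begin{equation}\label{u0}
z_0=Z\Pi-\Pi Z,\qquad u_0=\off(Z),\qquad\text{where }Z=w^Tt'w^{(p)}.
\end{equation}
Commutation with Frobenius says
\begin{equation}\label{frob}
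G^{-1}\varepsilon G=\begin{pmatrix}\phi a&p^{-1}\phi b\\p\phi c&\phi d\end{pmatrix},
\end{equation}
whose lower left block is
\begin{equation}\label{ll}
G_1^TcG_1=p\phi c+G_3^TaG_1+G_3^TbG_3-G_1^TdG_3 .
\end{equation}

\subsection{Upper bounds}

Call $x\in U_\infty(K)$ \emph{adapted} if $A_x$ is split and, for each $\alpha$, the basis vectors indexed by $I_\alpha$ come from the factor $A_\alpha$. Then $\varepsilon^\beta$ comes from $\operatorname{End}(A_x)[1/\ell]$.

\begin{proposition}\label{growth}
For all $x\in U_\infty(K)$ we have $v(u_n)\ge-Cp^nh$. If $x$ is adapted, then $v(u_n)\ge-C(n+1)h$.
\end{proposition}
\begin{proof}
It suffices to bound $m_n=\nu_n(\varepsilon)$. By \eqref{oc} and \eqref{frob},
\begin{equation}\label{abd}
p\max\big(\nu_n(a),\nu_{n+1}(b),\nu_{n-1}(c),\nu_n(d)\big)\le m_n+C(n+1)h .
\end{equation}
In particular $pm_{n-1}\le m_n+C(n+1)h$. Solving \eqref{ll} for $c$ gives $m_n\le\max(pm_{n-1},m_n/p)+C(n+1)h$. Hence
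\[|m_n-pm_{n-1}|\le C(n+1)h .\]
By Tate's telescoping argument, $\hat m=\lim m_n/p^n$ exists and satisfies $\hat m\le Ch$ and $|m_n-p^n\hat m|\le C(n+1)h$. It remains to show that $m_n=O(n)$ for adapted $x$. Here the implied constant may depend on $x$.

The ring $W^\dagger=\{y\in W(K):\nu_n(y)=O(n+1)\}$ is a henselian discrete valuation ring with uniformizer $p$ and residue field $K$ \cite{Ke}. Write $x=\xi(y)$ with $\xi:Y\to\sS$ as in \S1.4. By smoothness, $y$ lifts to $W^\dagger$. This gives a second lift $\theta':R\to W^\dagger$ of $x$, to which the splitting lifts. So the matrix of $\varepsilon$ on $\theta'^*\mathcal H$ has entries in $W^\dagger$.

The crystalline isomorphism between $\theta'^*\mathcal H$ and $\theta^*\mathcal H$ has matrix
\[\sum_\mu\frac{p^{|\mu|}}{\mu!}\Big(\frac{\theta'(X)-\theta(X)}p\Big)^\mu\theta(N_\mu),\]
where $N_\mu$ is the matrix of $\nabla(\partial/\partial X)^\mu$. The entries of $N_\mu$ have degree $O(|\mu|)$ in generators of $R$. The connection is nilpotent modulo $p$, so only terms with $|\mu|=O(n+1)$ contribute modulo $p^{n+1}$, even for $p=2$. Each such term is a polynomial over $W(k)$ of degree $O(n+1)$ in finitely many fixed elements of $W^\dagger$. By the product rule it has $\nu_n=O(n+1)$. Thus the isomorphism, and likewise its inverse, is defined over $W^\dagger$. Hence $m_n=O(n)$.
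\end{proof}

\subsection{Leading terms}

Put $\rho=(p+1)/(p-1)$.

\begin{lemma}\label{leading}
Let $x\in U_\infty(K)$ lie over an $\cO_K$-point of $\Spec R/p$. Suppose that $t\in\varpi\GL_g(\cO_K)$ with $v(\varpi)=1$, and that every coordinate $u_{0,j}$ of $u_0$ has valuation $-\rho$. Then $u_{n,j}/u_{0,j}^{p^n}\equiv1\pmod{\mathfrak m_K}$ for all $n,j$.
\end{lemma}
\begin{proof}
Lang's map is finite \'etale, so $w\in\varpi^{-1/(p-1)}\GL_g(\cO_K)$. Fix $\beta\ge2$. By \eqref{u0}, $v(z_0)=-\rho$ and $m_0=1$. As $G^{\pm1}$ has entries in $W(\cO_K)$, \eqref{abd} holds without error term. Thus $m_n\ge pm_{n-1}$ and $m_n=-v(c_n)$.

Let $n\ge1$. Read \eqref{ll} modulo $p^{n+1}$. Separate the contributions of $c_n,a_n,d_n$, and that of $c_{n-1}$ to $p\phi c$. All remaining terms have $\nu_n\le m_{n-1}$. Therefore
\[-v\big(t^Tc_nt-c_{n-1}^{(p)}\big)\le\max(m_{n-1},\,m_n/p-1).\]
It follows that $m_n-2\le\max(pm_{n-1},m_n/p-1)$. If $m_n/p-1>m_{n-1}$, then $m_n>pm_{n-1}+2\ge4$, which contradicts this. So the displayed maximum is $m_{n-1}$, which is less than $pm_{n-1}$. Multiplying by $(w^{(p)})^T$ and $w^{(p)}$ gives $v(z_n-z_{n-1}^{(p)})>v(z_{n-1}^{(p)})$. The lemma follows by induction.
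\end{proof}

\section{Non-Degeneracy of the Torelli Locus}

Let $V_0$ be the preimage of $V$ in $U_0$. The monodromy of $H^1_{\text{\'et}}(-,\F_p)$ on the ordinary locus of $\sM_g$ is $\GL_g(\F_p)$ \cite{Ek,AP}. This group has no nontrivial quotient in common with $\mathrm{Sp}_{2g}(\Z/\ell^2)$, so $V_0$ is irreducible. Fix $\gamma$ as in Proposition~\ref{integral}.

\subsection{The degree of $u_n$}

\begin{lemma}\label{ss}
There is a $K$-point over the generic point of $V_0$ which satisfies the hypotheses of Lemma~\ref{leading}, and at which the residues of the $\varpi^\rho u_{0,j}$ are algebraically independent over $k$.
\end{lemma}
\begin{proof}
The universal display \cite{NO} gives a matrix $T$ over $\widehat\cO_{\sS,x_0}$ with $T\equiv t\pmod{\mathfrak m^2}$, whose entries $T_{ij}$, $i\le j$, are coordinates. Along the locus where $E^I\times E^{I^c}$ deforms as a product, $T$ is the block sum of the corresponding matrices of the two factors.

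Take a chain of rational curves $P_2,\dots,P_{g-1}$. Attach a copy $E_i$ of $E$ to each $P_i$, and attach $E_1$ to $P_2$ and $E_g$ to $P_{g-1}$. The deformation ring of this stable curve is $k[[\tau_i,s_e]]$, where $\tau_i=T_{ii}$ and the $s_e$ smooth the $2g-3$ nodes. Let $[i,j]$ be the set of nodes separating $E_i$ from $E_j$. We claim that
\begin{equation}\label{path}
T_{ij}=\text{unit}\cdot\prod_{e\in[i,j]}s_e\qquad(i\ne j).
\end{equation}
Divisibility holds because the Jacobian is a product where $s_e=0$. To see that the quotient is a unit, put $s_e=0$ for $e\notin[i,j]$. The curve then has a genus two piece, whose stable model smooths $E_i\cup E_j$ with parameter $\prod_{e\in[i,j]}s_e$. In genus two, the Torelli map on curves of compact type is representable, birational and quasi-finite, hence an open immersion by Zariski's main theorem. So there $T_{12}$ is a unit times the smoothing parameter. This proves \eqref{path}.

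Let $\kappa$ be an algebraic closure of the fraction field of $k[[\tau,s]]$. Embed $k[[\tau,s]]$ in $\kappa[[\varpi^{1/2}]]$ by multiplying each $\tau_i$ by $\varpi$, and the parameter of the node on each $E_i$ by $\varpi^{1/2}$. This gives a $K$-point over the generic point of $V$, centred at $x_0$. The residue $\bar t$ of $t/\varpi$ is symmetric, with diagonal entries $\tau_i$ and other entries of the form \eqref{path}. In particular it is invertible. The lifts of the point to $V_0$ correspond to the solutions $\bar w\in\GL_g(\kappa)$ of $\bar w=\bar t\bar w^{(p)}$. The residue of $\varpi^\rho Z$ is then
\[\bar Z=\bar w^T\bar w^{(p)}=(\bar w^{(p)})^T\,\bar t\,\bar w^{(p)} .\]

To test independence, extend to $\kappa$ the monomial valuation $v'$ which gives weight $0$ to the $\tau_i$, weight $2$ to the nodes on $E_1$ and $E_g$, and weight $1$ to the other nodes. Then $v'(\bar t_{ij})=2+|i-j|$ for $i\ne j$. There is a solution $w_*$ with $v'(w_*-\diag(\tau_i^{-1/(p-1)}))\ge3$. Its matrix $Z_*$ satisfies
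\[v'(Z_*-\Delta\bar t\Delta)\ge3p\ge6,\qquad\Delta=\diag(\tau_i^{-p/(p-1)}).\]
So the entries of $Z_*$ with $|i-j|\le2$ have $v'\le4$, and all others have $v'\ge5$.

The leading terms of the entries with $0\le j-i\le2$ are the $\tau_i^{-\rho}$, and the monomials $\prod_{e\in[i,j]}s_e$ multiplied by nonzero functions of $\tau$. These $2g-3$ monomials are multiplicatively independent. Indeed, the distances among the triples $E_{i-1},E_i,E_{i+1}$ determine all edge lengths of the dual tree. Hence the $3g-3$ leading terms are algebraically independent.

Now take $\bar w=w_*\gamma$, so that $\off(\bar Z)=\off_\gamma(Z_*)$. By Proposition~\ref{integral}, for each $(i,j)$ in the band, some $\F_p$-linear combination of these $\delta$ elements equals $(Z_*)_{ij}$ plus a combination of entries outside the band. It has the same leading term as $(Z_*)_{ij}$. So the coordinates of $\off(\bar Z)$ are algebraically independent, and in particular nonzero.
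\end{proof}

\begin{proposition}\label{degree}
Let $L$ be a finite extension of the function field of a component of $V\times_{\sS}U_n$, containing the coordinates of $u_n$. These coordinates are algebraically independent, and
\[[L:k(u_n)]\ge p^{n\delta}[L:k(V_0)].\]
\end{proposition}
\begin{proof}
Lemma~\ref{ss} gives a discrete valuation $v_0$ of $k(V_0)$. Its residue field contains the $\delta-1$ independent residues of the ratios $u_{0,j}/u_{0,1}$, so $v_0$ is divisorial. Hence $\sum_{v|v_0}e(v|v_0)f(v|v_0)=[L:k(V_0)]$, the sum being over the extensions to $L$.

Lemma~\ref{leading} applies to every such $v$. It shows that the $u_{n,j}$ are algebraically independent and that all the $v$ restrict to the same valuation $v_\infty$ of $k(u_n)$, a multiple of minus the degree. The value group of $v_\infty$ is generated by $p^nv_0(u_{0,1})$. Its residue field is generated by the $p^n$-th powers of the residues above. So
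\[e(v|v_\infty)f(v|v_\infty)\ge p^n\,p^{n(\delta-1)}\,e(v|v_0)f(v|v_0).\]
Sum over $v$ and apply the fundamental inequality for $L/k(u_n)$.
\end{proof}

\subsection{Split points near $V$}

On $U_0$, the Hodge bundle has a basis $\omega_i$ dual to the columns of $w$; these are the bases fixed by the Cartier operator. Let $\vartheta_{ij}\in\Omega^1_{U_0}$ be the image of $\omega_i\omega_j$ under the Kodaira--Spencer isomorphism.

\begin{lemma}\label{forms}
The $\delta$ forms $\off(\vartheta)$ are a basis of $\Omega^1_{k(V_0)/k}$.
\end{lemma}
\begin{proof}
As $V_0$ is irreducible, we may check this on the family of Construction~\ref{graph}, using any Cartier-fixed basis. For the logarithmic differentials of the characters of the torus, $\vartheta_{ij}=d\log q_{ij}$ \cite[III.9]{FC}. Change this basis by $\gamma$. At the closed point, as logarithmic forms, $\off(\vartheta)=\sum_e\off_\gamma(Q_e)\,d\log s_e$. These form a basis by Proposition~\ref{integral}.
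\end{proof}

Put $N=\dim\sS-\delta$. After shrinking $U$, the ideal of $V\cap U$ has generators $f=(f_1,\dots,f_N)$ such that $(df,\off(\vartheta))$ is a basis of $\Omega^1_{U_0}$.

\begin{proposition}\label{distance}
Suppose $V\cap U$ has no split point. Then there is an integer $M$ such that $v(f(x))\le Mh(x)$ for every split point $x\in U(K)$ with $K=k((s))$.
\end{proposition}
\begin{proof}
After a finite extension of $K$, write $x=\xi(y)$ with $\xi:Y\to\sS$ as in \S1.4. Note that $\dim Y=N$. Normalize $v(s)=1$. Take smooth toroidal compactifications $\overline Y$ and $\overline\sS$, the latter fixed once and for all. No constant below depends on $\xi$.

An $\ell$-power isogeny over a discretely valued field extends to an \'etale isogeny of semi-abelian models, and so identifies their Hodge lattices. Hence the sections $\xi^*F_j$ extend over $\overline Y$. In a local trivialization, $v(\xi^*F_0(y))=h$.

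Choose coordinates $y_i$ on $\overline Y$ at the specialization of $y$, adapted to the boundary. Define a $k[[s,z_1,\dots,z_N]]$-point of $\overline Y$ by $y_i(y)(1+z_i)$ for the boundary coordinates and $y_i(y)+z_i$ for the others. At $z=0$, the $\partial/\partial z_i$ are a basis of the logarithmic tangent lattice of $\overline Y$. Kodaira--Spencer identifies the logarithmic cotangent bundle of a Siegel variety with $\operatorname{Sym}^2\mathbb E$. So these vectors span a direct summand of $x^*T_{\overline\sS}(-\log)$.

At an adapted lift of $x$, the forms $\off(\vartheta)$ kill these vectors. The basis $(df,\off(\vartheta))$ differs from a basis of the logarithmic cotangent lattice by a matrix which, with its inverse, has valuation at least $-Ch$. This is because the divisor of $F_0$ has support $\overline\sS\smallsetminus U$. It follows that
\[v\big(\det(\partial f_j/\partial z_i)(0)\big)\le Ch .\]

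Substitute $z=s^hz'$. Then $\xi^*F_0$ is $s^h$ times a unit of $k[[s,z']]$. So for a fixed integer $C_0$, the tuple $\Phi=s^{C_0h}\xi^*f$ has entries in $k[[s,z']]$. Its Jacobian at $0$ has valuation at most $C_1h$, with $C_1$ fixed. If $v(f(x))>2C_1h$, Hensel's lemma gives a zero of $\Phi$ in $(sk[[s]])^N$. This is a split point of $V\cap U$, contrary to assumption.
\end{proof}

\section{Proof of Theorem~\ref{main} in Complementary Dimension}

A \emph{split curve} is an irreducible curve in $\sS$ whose generic point is split.

\begin{lemma}\label{ambient}
There is an irreducible closed subvariety $V'\subset\sS$ of dimension $\delta+1$, containing $V$, in which the split curves are Zariski dense.
\end{lemma}
\begin{proof}
Let $\Lambda'$ be the span of the identity and the symmetric matrices with zero diagonal blocks. It has dimension $\delta+1$ and is transverse, with $\gamma=1$.

The monodromy pairings of degenerating Jacobians lie in the $\GL_g(\Z)$-translates of finitely many rational cones of dimension at most $\delta$, one for each stable graph. These translates are locally finite among positive definite forms. Choose a rational cone of positive definite forms which spans $\Lambda'$ and avoids them. Refine an admissible fan so that this cone is a union of cones, and so that the compactification $\overline\sS$ is smooth and projective. Let $\sigma$ be one of these cones spanning $\Lambda'$. Its stratum $O_\sigma$ has codimension $\delta+1$. It is disjoint from the closure $\overline V$ of $V$, since an arc centred on $O_\sigma$ has monodromy pairing in the interior of $\sigma$.

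The hypersurfaces of large degree containing $\overline V$ embed $\overline\sS\smallsetminus\overline V$. By Bertini, $N-1$ general ones cut out there a smooth irreducible variety of dimension $\delta+1$, which meets $O_\sigma$ transversally in a nonempty set. Its closure contains $V$, because every component of the full intersection has dimension greater than $\delta$. Let $V'$ be the part of this closure in $\sS$.

At a point of intersection with $O_\sigma$ we are in Setup~\ref{cusp}, with the $Q_e$ generating $\sigma$. Proposition~\ref{trop} gives a dense set of split $k((s))$-points of $V'$ with toric reduction. The Zariski closure of each is a positive-dimensional subvariety of split points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $\delta=3g-3$]
Suppose the split points are not dense in $V$. Choose $U$ so small that Proposition~\ref{distance} applies, and take $V'$ from Lemma~\ref{ambient}.

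Let $X$ be a normal projective model of $V'$ mapping to the minimal compactification, and let $H$ be the divisor of $F_0$ on $X$. After blowing up, the fractional ideals $\mathcal J=(f_1,\dots,f_N)\cO_X(MH)$ and $\mathcal J+\cO_X$ are invertible. Define an effective Cartier divisor $D$ by $\cO_X(-D)=\mathcal J(\mathcal J+\cO_X)^{-1}$. Its order along an arc is $\max(0,v(f)-Mh)$. So $D$ contains a prime divisor $\widetilde V$ dominating $V$. By Proposition~\ref{distance}, $D$ is disjoint from the strict transform of every split curve outside a proper closed subset of $V'$. Fix an ample divisor $P$ on $X$ with $P-H$ ample.

Fix $n$. Each split curve meeting $U$ has an adapted lift to $V'\times_\sS U_n$. These lifts are dense in some irreducible component. Adjoin the coordinates of $u_n$ to its function field, a purely inseparable extension. Choose a normal projective model $X_n$ of the result which maps to $X$ and on which $(1:u_n)$ is a morphism to $\mathbb P^\delta$. Let $d_n=\deg(X_n/X)$, and let $L_n$ be the pullback of the hyperplane class, a nef class. We use the same letters for divisors on $X$ and their pullbacks to $X_n$.

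Proposition~\ref{growth}, applied at every place of the lifted curves, gives a dense set of complete curves $\Gamma\subset X_n$ with
\begin{equation}\label{curves}
D\cdot\Gamma=0,\qquad L_n\cdot\Gamma\le C_2(n+1)\,P\cdot\Gamma,\qquad P\cdot\Gamma>0,
\end{equation}
where $C_2$ is an integer independent of $n$ and $\Gamma$. Applied at the prime divisors of $X_n$, it shows that $Cp^nH-L_n$ is linearly equivalent to an effective divisor. By nefness,
\[L_n^j\cdot P^{\delta+1-j}\le Cp^{nj}d_n\qquad(0\le j\le\delta).\]

The prime divisors $W$ of $X_n$ dominating $\widetilde V$ have ramification indices $e_W$ with $\sum e_W[k(W):k(\widetilde V)]=d_n$. By Proposition~\ref{degree},
\[L_n^\delta\cdot D\ge\sum_We_W[k(W):k(u_n)]\ge p^{n\delta}d_n/|\GL_g(\F_p)| .\]

Put $\mathcal L=L_n/(C_2(n+1))$ and $a_n=p^n/(n+1)$. For a constant $C_3$ independent of $n$, we then have
\[\mathcal L^j\cdot P^{\delta+1-j}\le C_3a_n^jd_n,\qquad\mathcal L^\delta\cdot D\ge C_3^{-1}a_n^\delta d_n .\]
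Choose an integer $M'\ge3C_3^2$, and write $M'D-2P=P_1-P_2$ with $P_1,P_2$ ample on $X$. Then
\begin{align*}
(\mathcal L+P_1)^{\delta+1}-(\delta+1)(\mathcal L+P_1)^\delta\cdot P_2
&\ge(\delta+1)\,\mathcal L^\delta\cdot(M'D-2P)-Ca_n^{\delta-1}d_n\\
&\ge\big(C_3a_n-C\big)a_n^{\delta-1}d_n .
\end{align*}
This is positive for large $n$.

Siu's criterion \cite[Thm.~2.2.15]{La}, whose proof is valid in any characteristic, says that a difference $\mathcal A-\mathcal A'$ of nef $\mathbb Q$-divisors on a projective variety of dimension $\delta+1$ is big if $\mathcal A^{\delta+1}>(\delta+1)\mathcal A^\delta\cdot\mathcal A'$. So for large $n$, a multiple of $\mathcal L+M'D-2P$ is linearly equivalent to an effective divisor. Some curve $\Gamma$ as in \eqref{curves} is not contained in its support. Then
\[0\le(\mathcal L+M'D-2P)\cdot\Gamma\le-P\cdot\Gamma<0,\]
a contradiction. Hence the split points are dense in $V$, and so in $\sM_{g,k}$.
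\end{proof}

\begin{thebibliography}{DGH}
\small
\bibitem[AHS]{AHS} Asvin G., Q. He, A. N. Shankar, \emph{Just-likely intersections on Hilbert modular surfaces}, arXiv:2209.02806.
\bibitem[AP]{AP} J. Achter, R. Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, IMRN (2008).
\bibitem[Be]{Be} P. Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. SMF 23 (1986).
\bibitem[CGJ]{CGJ} R. Coleman, F. Gouv\^ea, N. Jochnowitz, \emph{$E_2$, $\Theta$, and overconvergence}, IMRN (1995).
\bibitem[Ch]{Ch} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).
\bibitem[CO]{CO} C.-L. Chai, F. Oort, \emph{Hypersymmetric abelian varieties}, Pure Appl. Math. Q. 2 (2006).
\bibitem[CP]{CP} E. Colombo, G. P. Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).
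\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao, P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).
\bibitem[DLZ]{DLZ} C. Davis, A. Langer, T. Zink, \emph{Overconvergent de Rham--Witt cohomology}, Ann. Sci. ENS 44 (2011).
\bibitem[DS]{DS} B. Dwork, S. Sperber, \emph{Logarithmic decay and overconvergence of the unit root and associated zeta functions}, Ann. Sci. ENS 24 (1991).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{The action of monodromy on torsion points of Jacobians}, in Arithmetic Algebraic Geometry, Progr. Math. 89 (1991).
\bibitem[Et]{Et} J.-Y. \'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. ENS 35 (2002).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.
\bibitem[JSY]{JSY} R. Jiang, A. N. Shankar, Z. Yang, \emph{Picard rank jumps for families of K3 surfaces in positive characteristic}, arXiv:2603.22678.
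\bibitem[Ke]{Ke} K. Kedlaya, \emph{New methods for $(\varphi,\Gamma)$-modules}, Res. Math. Sci. 2 (2015).
\bibitem[Kl]{Kl} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).
\bibitem[KM]{KM} J. Kramer-Miller, \emph{The monodromy of unit-root $F$-isocrystals with geometric origin}, arXiv:1812.02803.
\bibitem[KU]{KU} N. Khelifa, D. Urbanik, \emph{Existence and density of typical Hodge loci}, J. reine angew. Math. (2025).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem[MST]{MST} D. Maulik, A. N. Shankar, Y. Tang, \emph{Picard ranks of K3 surfaces over function fields and the Hecke orbit conjecture}, Invent. Math. 228 (2022).
\bibitem[NO]{NO} P. Norman, F. Oort, \emph{Moduli of abelian varieties}, Ann. of Math. 112 (1980).
\bibitem[OP]{OP} B. Osserman, S. Payne, \emph{Lifting tropical intersections}, Doc. Math. 18 (2013).
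\bibitem[Ta]{Ta} S. Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, Algebra Number Theory 19 (2025).
\bibitem[UY]{UY} D. Urbanik, Z. Yang, \emph{Special loci in the moduli of curves}, arXiv:2610.08382.
\end{thebibliography}

\end{document}
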